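\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\G{\Gamma}
\def\cH{\mathcal H}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\FR}{FR}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}

\title[Property (T), free products, and $\out(A_\G)$]{Property (T), free products, and outer automorphisms of right-angled Artin groups}
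\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $N$ such that the Fouxe-Rabinovitch group of every finitely generated group of free rank at least $N$ has Kazhdan's property (T). The proof uses no computer calculation, even in the case of $\aut(F_n)$. We also decide when the outer automorphism group of a right-angled Artin group has property (T), for all graphs whose domination classes are sufficiently big: the group is either Kazhdan or large, according to the position of the separating intersections of links.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The outer automorphism groups of right-angled Artin groups (RAAGs) $A_\G$ include $\out(F_n)$ and $\mathrm{GL}_n(\Z)$. Both of these are virtually free for $n=2$, and both have Kazhdan's property (T) for $n\geq4$. Day and Wade \cite{DW} proposed to locate the same change of behavior in the whole family. They asked when $\out(A_\G)$ is virtually a RAAG, and showed that the subgroup generated by partial conjugations is a RAAG or not according to the arrangement of the \emph{separating intersections of links} (SILs) in $\G$. Wiedmer \cite{W} later showed that every RAAG has finite index in some $\out(A_\G)$. Our subject is the high-rank end of the family.

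\begin{question}\label{q:raag}
For which graphs $\G$ does $\out(A_\G)$ have property (T)?
\end{question}

Aramayona--Mart\'inez-P\'erez \cite{AMP} and Guirardel--Sale \cite{GS} found obstructions. Sale \cite{Sale} answered the question for graphs without SILs, and for graphs in which every domination class generates an abelian group. When SILs and non-abelian classes occur together, one meets automorphism groups of free products. This raises a question that has nothing to do with graphs.

\begin{question}\label{q:free}
When does the automorphism group of a free product have property (T)?
\end{question}

\subsection{Property (T) for automorphism groups}
For free groups the answer is known.

\begin{thmA}[Kaluba--Nowak--Ozawa \cite{KNO}, Kaluba--Kielak--Nowak \cite{KKN}, Nitsche \cite{Ni}]\label{t:known}
The group $\aut(F_n)$ has property (T) for $n\geq 4$.
\end{thmA}

It fails for $n=2,3$, as does property (T) for $\out(F_n)$ \cite{Mc,GL}. The proofs of Theorem~\ref{t:known} verify Ozawa's criterion \cite{Oz} by finding a sum of squares in a group ring with a computer. We know of no earlier computer-free proof for any $n$. For other free products there are results on the weaker property (FA); see Andrew \cite{An}. Theorem~\ref{t:known} does not extend to them formally, since a group generated by Kazhdan subgroups need not be Kazhdan.

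\subsection{Results}
A finitely generated group has a \emph{Grushko decomposition}
\[G=A_1*\cdots*A_k*F_n,\]
in which each $A_j$ is nontrivial, freely indecomposable and not infinite cyclic. The number $n$ is the \emph{free rank} of $G$. The \emph{Fouxe-Rabinovitch group} $\FR(G)$ consists of the automorphisms whose restriction to each $A_j$ is conjugation by some element of $G$. Our main theorem answers Question~\ref{q:free} in all sufficiently large free ranks.

\begin{thmA}\label{t:main}
There is a constant $N$ such that $\FR(G)$ has property (T) for every finitely generated group $G$ of free rank at least $N$. For such a group the following are equivalent:
\begin{enumerate}
\item $\aut(G)$ has property (T).
\item $\out(G)$ has property (T).
\item $\out(A_j)$ has property (T) for every $j$.
\end{enumerate}
\end{thmA}

The constant depends neither on the factors nor on their number. We do not use Theorem~\ref{t:known}, so the case $k=0$ gives a proof by hand that $\aut(F_n)$ is Kazhdan for large $n$. If $\G$ has at least $N$ isolated vertices, Theorem~\ref{t:main} says that $\out(A_\G)$ is Kazhdan exactly when $\out(A_{\G'})$ is Kazhdan for every component $\G'$ of $\G$.

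The method also applies to connected graphs. Write $u\leq w$ if $\lk(u)\subset\st(w)$. The equivalence classes of this preorder are the \emph{classes} of $\G$. For a set of vertices $E$, let $\partial E$ be the set of vertices outside $E$ that have a neighbor in $E$.

\begin{definition}
A \emph{SIL} $(x,w\,|\,E)$ consists of distinct nonadjacent vertices $x,w$ and a common component $E$ of $\G-\st(x)$ and $\G-\st(w)$. It is \emph{absorbed} if some vertex $z$ satisfies
\[\partial E\subset\lk(z)\subset\lk(x)\cap\lk(w).\]
\end{definition}

A group is \emph{large} if a finite-index subgroup maps onto $F_2$. Large groups do not have property (T).

\begin{thmA}\label{t:raag}
For every $m$ there is a number $N(m)$ with the following property. Suppose that $\G$ has at most $m$ classes, each with at least $N(m)$ vertices. Then either:
\begin{itemize}
\item every SIL is absorbed, and $\out(A_\G)$ has property (T); or
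\item some SIL is not absorbed, and $\out(A_\G)$ is large.
\end{itemize}
\end{thmA}

\begin{example}
Let $A$ be the RAAG of a pentagon, so that $\out(A)$ is finite. Then $\out(A*A)$ is virtually the RAAG $A\times A$. The group $\out(A*A*F_n)$ maps onto $\out(F_n)$, so it is not Kazhdan for $n=2,3$. It is Kazhdan for $n\geq N$.
\end{example}

\begin{example}
Let $A_\G$ be a graph product of free groups of sufficiently high rank over a fixed finite tree $T$. A SIL that is not absorbed arises exactly from three branches at a vertex of $T$ with no adjacent leaf. So $\out(A_\G)$ is Kazhdan if every vertex of valence at least three is adjacent to a leaf, and is large otherwise.
\end{example}

Our constants are not explicit. We do not settle Question~\ref{q:free} for free ranks between $4$ and $N$, nor Question~\ref{q:raag} for all graphs with small classes.

Several ingredients come from earlier work. We expand the square of the Laplacian as in \cite{KKN}, and pass to a limiting cocycle as in Shalom \cite{Sh}; cocycles are also the point of view of \cite{Ni}. Ozawa \cite{Oz2} gave a computer-free treatment of a related inequality for elementary matrices of large size. Weak limits of permutations come from Olshanski's theory of tame representations \cite{Ol}, and Neretin \cite{Ne} studied the corresponding double cosets in $\aut(F_\infty)$. The last step for $\aut(F_n)$ resembles Bridson's use of the centralizer of a Nielsen move \cite{Br}, and rests on a relation of the kind found in Jensen--Wahl \cite{JW}. Projections associated to infinite subgroups are used as in Ershov--Jaikin-Zapirain \cite{EJ}. The second alternative of Theorem~\ref{t:raag} adapts the special SILs of \cite{GS}.

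Section~\ref{s:background} fixes notation and collects some elementary estimates. In Section~\ref{s:free} we prove a spectral gap for $\aut(F_n)$ that is linear in $n$; this section does not involve free products or graphs. We then enlarge $\aut(F_n)$ by one family of generators at a time, obtaining Theorem~\ref{t:main} in Section~\ref{s:products} and Theorem~\ref{t:raag} in Section~\ref{s:raags}.

\section{Fixed vectors and automorphisms}\label{s:background}

\subsection{Spectral gaps}
All representations are orthogonal representations on real Hilbert spaces. Given a representation of a group $\Lambda$ and a subgroup $Y$, let $P_Y$ be the orthogonal projection onto the $Y$-fixed vectors, and put $\delta_Y(v)=\|v-P_Yv\|$. This is a seminorm which increases with $Y$. Since $P_Yv$ lies in the closed convex hull of the orbit $Yv$,
\begin{equation}\label{e:orbit}
\delta_Y(v)\leq\sup_{y\in Y}\|v-yv\|\leq2\delta_Y(v).
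\end{equation}
The group $\Lambda$ has \emph{property (T)} if there are a finite set $S\subset\Lambda$ and a constant $C$ such that $\delta_\Lambda(v)\leq C\max_{s\in S}\|v-sv\|$ in every representation. Property (T) passes to quotients and extensions, and between a group and its finite-index subgroups \cite{BHV}. For $Q\leq\Lambda$ and $s\in\Lambda$ we have
\begin{equation}\label{e:tower}
\delta_\Lambda(v)\leq\delta_Q(v)+\delta_\Lambda(P_Qv),\qquad \|P_Qv-sP_Qv\|\leq\|v-sv\|+2\delta_Q(v).
\end{equation}
Thus, if $Q$ has property (T), it suffices to check the defining inequality for $\Lambda$ on $Q$-fixed vectors. We will do this with a relative form of Ozawa's criterion.

\begin{lemma}\label{l:gap}
Let $Q\leq\Lambda$, and let $M$ be a bounded positive self-adjoint operator on a representation of $\Lambda$. Suppose that every $Q$-fixed $v$ with $\<Mv,v\>=0$ is $\Lambda$-fixed. If $c>0$ and $\|P_QMv\|^2\geq c\<Mv,v\>$ for all $Q$-fixed $v$, then
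\[\delta_\Lambda(v)^2\leq c^{-1}\<Mv,v\>\quad\text{for all $Q$-fixed $v$.}\]
\end{lemma}

\begin{proof}
The restriction $D$ of $P_QM$ to the $Q$-fixed vectors is positive and satisfies $D^2\geq cD$. Its spectrum therefore lies in $\{0\}\cup[c,\infty)$, and its kernel consists of $\Lambda$-fixed vectors.
\end{proof}

For $g\in\Lambda$ put $M_g=(1-g)^*(1-g)=2-g-g^{-1}$. Then $\<M_gv,v\>=\|v-gv\|^2$ and $\|M_gv\|\leq2\|v-gv\|$. If $g$ and $h$ commute, then
\begin{equation}\label{e:comm}
\<M_gv,M_hv\>=\|(1-g)(1-h)v\|^2.
\end{equation}

\begin{lemma}\label{l:corr}
Let $v$ be fixed by $H\leq\Lambda$, let $u_1,u_2,u_3\in\Lambda$, and put $d=\|v-u_1v\|$.
\begin{enumerate}
\item If the $u_i$ commute and every nonempty product of distinct $u_i$ is $H$-conjugate to $u_1$, then $\|(1-u_1)(1-u_2)v\|\geq d/2$.
\item If $u_2$ and the four elements $u_1^{\pm1}u_2^{\pm1}$ are $H$-conjugate to $u_1$, then $\<M_{u_1}v,M_{u_2}v\>=2d^2$.
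\end{enumerate}
\end{lemma}

\begin{proof}
For (1), expanding the product gives
\[\<(1-u_1)(1-u_2)(1-u_3)v,v\>=\|v\|^2-(3-3+1)\<u_1v,v\>=d^2/2.\]
The left side is at most $\|(1-u_1)(1-u_2)v\|\,d$. For (2), each of the four triangles with vertices $v$, $u_1^{\pm1}v$, $u_2^{\pm1}v$ is equilateral of side $d$. So the inner product is a sum of four terms equal to $d^2/2$.
\end{proof}

\subsection{Automorphisms of free groups}
Automorphisms are composed from right to left, and fix any generator whose image is not specified. Let $F_n$ have basis $x_1,\dots,x_n$, and put $H_n=\aut(F_n)$. For $i\neq j$ let
\[R_{ij}\colon x_i\mapsto x_ix_j,\qquad L_{ij}\colon x_i\mapsto x_jx_i,\qquad \e_i\colon x_i\mapsto x_i^{-1}.\]
The \emph{Nielsen moves} are the $R_{ij}^{\pm1}$ and $L_{ij}^{\pm1}$. Let $S_{ij}$ be the set of the eight moves with indices $i$ and $j$, in either order. The finite group $W_n$ of signed permutations of the basis acts transitively on the Nielsen moves by conjugation, and together they generate $H_n$. For a finite set of indices $I$, let $H_I$ be the automorphism group of $\<x_i:i\in I\>$, extended by the identity.

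\subsection{Right-angled Artin groups}
The group $A_\G$ is generated by the vertices of the finite graph $\G$, with adjacent vertices commuting. The link $\lk(y)$ is the set of neighbors of $y$, and $\st(y)=\lk(y)\cup\{y\}$. We write $[y]$ for the class of $y$, and $u<y$ if $u\leq y$ and $u\notin[y]$. Each class spans a complete or an edgeless subgraph, and a vertex outside a class is adjacent to all or none of its members \cite{CV}.

For distinct vertices $u\leq y$ there is a \emph{transvection} $R_u(y)\colon u\mapsto uy$. For a component $K$ of $\G-\st(y)$ there is a \emph{partial conjugation} $\pi^y_K$, which sends each $u\in K$ to $y^{-1}uy$. The product of the $\pi^y_K$ over all $K$ is inner. Transvections, partial conjugations and inversions generate a finite-index subgroup $\out^0(A_\G)$ of $\out(A_\G)$ \cite{La,Se}.

If $K=\{u\}$ is a single vertex, then $u\leq y$, and $\pi^y_K$ is a product of transvections and inversions. Otherwise we call $K$ \emph{big}. A vertex $u$ of a big component has a neighbor in it, so $u\not\leq y$. It follows that a big component is a union of classes other than $[y]$, and is a component of $\G-\st(y')$ for every $y'\in[y]$.

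\begin{lemma}[{\cite[Lemmas 2.1 and 2.4, Theorem 2.5]{DW}}]\label{l:DW}
Partial conjugations with equal or adjacent multipliers commute. Suppose that $y,w$ are distinct and nonadjacent, and that $K$ is a component of $\G-\st(y)$ which does not contain $w$ and is not a component of $\G-\st(w)$. Then $\pi^y_K$ commutes with every partial conjugation with multiplier $w$.
\end{lemma}

\section{A spectral gap for $\aut(F_n)$}\label{s:free}

\begin{theorem}\label{t:gap}
There are constants $n_0$ and $C_0$ such that, for $n\geq n_0$, every $W_n$-fixed vector $v$ in a representation of $H_n$ satisfies
\[\delta_{H_n}(v)^2\leq C_0\,n\,\|v-R_{12}v\|^2.\]
In particular $H_n$ has property (T) for $n\geq n_0$.
\end{theorem}

An estimate of this order also follows from the computer-assisted results of \cite{KKN}. Our proof is by contradiction and takes up the next three subsections.

\subsection{A cocycle in infinite rank}
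The operator $\Delta=\sum_{i<j}\sum_{s\in S_{ij}}(1-s)$ is positive and commutes with $W_n$. For $W_n$-fixed $v$ we have
\[\<\Delta v,v\>=4\binom n2\|v-R_{12}v\|^2.\]
By Lemma~\ref{l:gap}, it is enough to find $c>0$ such that $\|\Delta v\|^2\geq cn\<\Delta v,v\>$ for all such $v$ and all large $n$. Assume that there is no such $c$. Then there are ranks $n_p\to\infty$ and $W_{n_p}$-fixed vectors $v_p$, in representations of $H_{n_p}$, with
\begin{equation}\label{e:bad}
\|v_p-R_{12}v_p\|=1,\qquad\|\Delta v_p\|^2<\frac{n_p}{p}\<\Delta v_p,v_p\>.
\end{equation}

Let $H_\infty=\bigcup H_n$ and $W_\infty=\bigcup W_n$. For each $g\in H_\infty$, the vectors $b_p(g)=gv_p-v_p$ are defined for large $p$ and have bounded norm. In an ultraproduct $\cH$ of the representations they define a vector $b(g)$. The group $H_\infty$ acts on $\cH$, and
\[b(gh)=b(g)+gb(h),\qquad b|_{W_\infty}=0,\qquad\|b(R_{12})\|=1.\]
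In particular $b(wgw^{-1})=wb(g)$ for $w\in W_\infty$. By \eqref{e:comm}, commuting elements $g,h$ satisfy
\begin{equation}\label{e:star}
\<b(g)+b(g^{-1}),\,b(h)+b(h^{-1})\>=\|(1-h)b(g)\|^2.
\end{equation}
We will repeatedly use the following consequence of the cocycle identity:
\begin{equation}\label{e:hom}
\text{if $Z$ fixes $\xi$, then $g\mapsto\<\xi,b(g)\>$ is a homomorphism $Z\to\R$.}
\end{equation}

For finite $I$, let $H^I$ be the union of the groups $H_J$ with $J$ disjoint from $I$. Let $\cH_I$ be the space of $H^I$-fixed vectors, and let $P_I$ be the projection onto it. Put $\beta_{ij}=\sum_{s\in S_{ij}}b(s)$.

\begin{lemma}\label{l:tame}
We have $\<\beta_{12},\beta_{13}\>\leq0$, and $b(g)\in\cH_I$ for all $g\in H_I$.
\end{lemma}

\begin{proof}
Let $\alpha_p$ and $\omega_p$ be the inner products $\<\beta_{12},\beta_{13}\>$ and $\<\beta_{12},\beta_{34}\>$, computed with $b_p$ in place of $b$. Expand $\|\Delta v_p\|^2$, discard the diagonal terms, and divide by $\binom{n_p}2$. By symmetry, \eqref{e:bad} gives
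\[2(n_p-2)\alpha_p+\binom{n_p-2}{2}\omega_p<\frac{4n_p}{p}.\]
Here $|\alpha_p|\leq64$, and $\omega_p\geq0$ by \eqref{e:comm}. Hence $\limsup\alpha_p\leq0$ and $\omega_p\to0$. This proves the first assertion.

It also shows, by \eqref{e:star}, that $tb(s)=b(s)$ whenever $s,t$ are Nielsen moves with disjoint indices. A signed permutation supported away from the indices of $s$ fixes $b(s)$ as well. So the second assertion holds for generators of $H_I$. It follows in general because $H_I$ commutes with $H^I$, and so preserves $\cH_I$.
\end{proof}

\subsection{Sending an index to infinity}
We write $(j\,l)$ for the transposition of $x_j$ and $x_l$.

\begin{lemma}\label{l:weak}
If $j\notin I$ and $\xi\in\cH_{I\cup\{j\}}$, then $(j\,l)\xi$ converges weakly to $P_I\xi$ as $l\to\infty$.
\end{lemma}

\begin{proof}
Each element of $H^I$ fixes $(j\,l)\xi$ for all large $l$, so every weak accumulation point lies in $\cH_I$. Also $P_I(j\,l)\xi=P_I\xi$ for $l\notin I$.
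\end{proof}

\begin{proposition}\label{p:vanish}
For every $s\in S_{12}$ we have $P_{\{1\}}b(s)=0$.
\end{proposition}

\begin{proof}
Put $P=P_{\{1\}}$. The number $\<\beta_{12},\beta_{1l}\>$ is independent of $l\geq3$ and tends to $\|P\beta_{12}\|^2$. By Lemma~\ref{l:tame}, $P\beta_{12}=0$. We must separate the eight terms of this sum.

For $g\in H_\infty$, define an affine map of $\cH_{\{1\}}$ by
\[\widetilde g(\xi)=P\big(g\xi+b(g)\big).\]
The group $H^{\{1\}}$ has no nonzero homomorphism to $\R$, because signed permutations have finite order and each Nielsen move is conjugate to its inverse. So \eqref{e:hom} gives $Pb(z)=0$ for $z\in H^{\{1\}}$. We obtain two rules:
\begin{enumerate}
\item[(a)] $\widetilde{zgw}=\widetilde g$ for $z\in H^{\{1\}}$ and $w\in W_\infty\cap H^{\{1\}}$.
\item[(b)] $\widetilde{gh}=\widetilde g\,\widetilde h$ if $g\in H_{\{1,j\}}$ and $h\in H_{\{1,l\}}$, with $1,j,l$ distinct.
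\end{enumerate}
To check (b), put $\eta=h\xi+b(h)\in\cH_{\{1,l\}}$. For large $q$, the transposition $(l\,q)$ commutes with $g$, so $Pg\eta=Pg(l\,q)\eta$. Lemma~\ref{l:weak} now gives $Pg\eta=PgP\eta$, as required.

Let $\rho,\lambda,\kappa_+,\kappa_-$ be the affine maps associated to $R_{12},L_{12},R_{21},R_{21}^{-1}$, and let $r,\ell,k_+,k_-$ be their values at $0$. By (a), the index $2$ may be replaced by any index other than $1$. Conjugating by $\e_2$ shows that $R_{12}^{-1},L_{12}^{-1},L_{21}^{-1},L_{21}$ also give $\rho,\lambda,\kappa_+,\kappa_-$, respectively. Thus $P\beta_{12}=0$ reads
\begin{equation}\label{e:harm}
r+\ell+k_++k_-=0.
\end{equation}
The linear parts $\rho_0$ and $\lambda_0$ of $\rho$ and $\lambda$ are self-adjoint contractions. The linear parts of $\kappa_+$ and $\kappa_-$ are adjoint to each other.

We first show that $\kappa_+=\kappa_-$. The relation
\begin{equation}\label{e:double}
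R_{21}R_{31}=R_{32}^{-1}R_{21}R_{32}
\end{equation}
and rule (b) show that the linear part of $\kappa_+$ is idempotent. An idempotent contraction is an orthogonal projection. So $\kappa_+$ and $\kappa_-$ have the same linear part $\kappa_0$. They commute, since $R_{21}$ and $R_{31}^{-1}$ do. Evaluating at $0$, we find that $\xi=k_+-k_-$ satisfies $\kappa_0\xi=\xi$. Hence $\<R_{j1}\xi,\xi\>=\|\xi\|^2$, so $\xi$ is fixed by every $R_{j1}$, as well as by $H^{\{1\}}$. By \eqref{e:hom} and \eqref{e:double}, we get $\<\xi,b(R_{31}^{\pm1})\>=0$. Thus $\<\xi,k_\pm\>=0$, and $\xi=0$. Write $\kappa$ and $k$ for the common map and its value at $0$.

Next, the relations
\[R_{12}L_{13}=L_{13}R_{12},\qquad R_{13}R_{21}^{-1}=R_{23}^{-1}R_{21}^{-1}R_{13}\]
show, by (a) and (b), that $\rho$ commutes with $\lambda$ and with $\kappa$. Evaluating at $0$ gives
\[(1-\rho_0)\ell=(1-\lambda_0)r,\qquad(1-\rho_0)k=(1-\kappa_0)r.\]
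Applying $1-\rho_0$ to \eqref{e:harm}, we obtain
\[\big((1-\rho_0)+(1-\lambda_0)+2(1-\kappa_0)\big)r=0.\]
The three operators are positive, so $\<\rho_0r,r\>=\|r\|^2$. Hence $R_{12}$ fixes $r$. So does $\e_2$, which conjugates $R_{12}$ to its inverse. By \eqref{e:hom}, we have $\|r\|^2=\<r,b(R_{12})\>=0$. Finally $\ell=\e_1r=0$, and $k=0$ by \eqref{e:harm}.
\end{proof}

\subsection{The centralizer of a Nielsen move}
By Proposition~\ref{p:vanish}, Lemma~\ref{l:weak} and symmetry, the value of $b$ on a Nielsen move tends weakly to zero when one index is fixed and the other tends to infinity.

\begin{lemma}\label{l:fix}
Let $g\in H_I$ commute with $h\in H_{I\cup\{j\}}$, where $j\notin I$, and put $h_l=(j\,l)h(j\,l)$. If $b(h_l)$ and $b(h_l^{-1})$ tend weakly to zero, then $h$ fixes $b(g)$ and $\<b(g),b(h)\>=0$. In particular, this conclusion holds for commuting Nielsen moves with exactly one index in common.
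\end{lemma}

\begin{proof}
Replacing $h$ by $h_l$, for large $l$, changes neither side of \eqref{e:star} nor $\<b(g),b(h)\>$. Let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Consider the automorphism
\[h=R_{13}R_{23}L_{23}^{-1}\colon\quad x_1\mapsto x_1x_3,\quad x_2\mapsto x_3^{-1}x_2x_3.\]
It commutes with $R_{12}$, and evaluation on $x_1,x_2,x_3$ gives
\begin{equation}\label{e:twist}
hR_{32}h^{-1}=L_{32}R_{12}^{-1}.
\end{equation}
By Lemma~\ref{l:fix}, the move $R_{13}$ fixes $b(R_{23})$ and $b(L_{23}^{-1})$. The moves $R_{24}$ and $R_{43}$ fix $b(L_{23}^{-1})$ for the same reason, and hence so does $R_{23}=R_{24}^{-1}R_{43}R_{24}R_{43}^{-1}$. Therefore
\[b(h)=b(R_{13})+b(R_{23})+b(L_{23}^{-1}).\]
Conjugating by $\e_3$ gives the same formula with all four automorphisms inverted. So Lemma~\ref{l:fix} applies to $g=R_{12}$ and $h$, with $j=3$.

We now know that $\xi=b(R_{12})$ is fixed by $h$, $R_{32}$ and $L_{32}$, and is orthogonal to $b(R_{32})$ and $b(L_{32})$. Let $\phi$ be the homomorphism \eqref{e:hom} on the stabilizer of $\xi$. By \eqref{e:twist}, this stabilizer contains $R_{12}$, and
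\[\|\xi\|^2=\phi(R_{12})=\phi(L_{32})-\phi(R_{32})=0.\]
This contradicts $\|b(R_{12})\|=1$.
\end{proof}

\subsection{Averaging}
The linear dependence on $n$ in Theorem~\ref{t:gap} enters the rest of the paper through the following corollary. From now on, constants implied by $O(\cdot)$ are absolute.

\begin{corollary}\label{c:avg}
Let $n\geq n_0$, let $\xi$ be fixed by $H_{\{2,\dots,n\}}$, and put $\xi'=(1\,2)\xi$. Then:
\beg{enumerate}
\item $\|P_{W_n}\xi-P_{H_n}\xi\|=O(n^{-1/2})\|\xi\|$.
\item $\|P_{H_n}\xi\|^2\geq\<\xi,\xi'\>-O(n^{-1})\|\xi\|^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The vector $\bar\xi=P_{W_n}\xi$ is the average of the $2n$ vectors $\xi_i^+=(1\,i)\xi$ and $\xi_i^-=(1\,i)\e_1\xi$. The move $R_{12}$ fixes those with $i\geq3$, so $\|\bar\xi-R_{12}\bar\xi\|\leq4\|\xi\|/n$. Theorem~\ref{t:gap} applied to $\bar\xi$ gives (1).

For $i\neq j$, each inner product $\<\xi_i^\pm,\xi_j^\pm\>$ equals $\<\xi,\xi'\>$. Thus $\|\bar\xi\|^2\geq\<\xi,\xi'\>-2\|\xi\|^2/n$. Since $\|P_{H_n}\xi\|^2=\|\bar\xi\|^2-\|\bar\xi-P_{H_n}\xi\|^2$, we get (2).
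\end{proof}

\section{Automorphisms of free products}\label{s:products}

\subsection{Generators}
Let $G=A*F_n$, where $A=A_1*\cdots*A_k$ and the $A_j$ are finitely generated. The group $H=H_n$ acts on $G$, fixing $A$ pointwise. For $a\in A$, let $R_i(a)$ send $x_i$ to $x_ia$. For $J\subset\{1,\dots,k\}$ and $g$ in the subgroup generated by $F_n$ and the $A_l$ with $l\notin J$, let $C_J(g)$ send $a$ to $g^{-1}ag$ for all $a\in A_j$, $j\in J$. We abbreviate $C_{\{j\}}$ to $C_j$.

The maps $R_i$ and $C_J$ are homomorphisms. The groups $R_i(A)$ commute with one another, as do the groups $C_j(F_n)$. For $\phi\in H$ and $g\in F_n$ we have $\phi C_J(g)\phi^{-1}=C_J(\phi(g))$. For $B\leq A$, put
\[Q(B)=\<H,R_1(B)\>,\qquad\Phi=\<Q(A),C_1(x_1),\dots,C_k(x_1)\>.\]
Let $\iota\in H$ be the automorphism $g\mapsto x_1^{-1}gx_1$ of $F_n$.

\begin{lemma}\label{l:FR}
If $n\geq1$ and the decomposition of $G$ is a Grushko decomposition, then $\Phi=\FR(G)$. This group contains all inner automorphisms.
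\end{lemma}

\begin{proof}
Let $\Sigma$ be the group of automorphisms that fix $F_n$ pointwise and permute the subgroups $A_j$. By the theorem of Fouxe-Rabinovitch (see \cite{Gi}), $\aut(G)$ is generated by $\Sigma$, by $H$, and by the elements $R_i(a)$, $C_j(x_i)$ and $C_j(a')$, where $a\in A$ and $a'\in A_l$ with $l\neq j$. The last of these lie in $\Phi$, since
\[R_1(a')C_j(x_1)R_1(a')^{-1}=C_j(x_1)C_j(a').\]
As $\Sigma$ normalizes $\Phi$, we have $\aut(G)=\Phi\Sigma$. Clearly $\Phi\leq\FR(G)$.

The elements of $G$ whose inner automorphisms lie in $\Phi$ form a $\Phi$-invariant subgroup. It contains $x_1$, because $C_{\{1,\dots,k\}}(x_1)\iota$ is conjugation by $x_1$. So it contains every $x_i$ and every $x_1a$, and is all of $G$.

For $a\in A_j$, conjugating $A_j$ alone by $a$ differs by an inner automorphism from conjugating all the $x_i$ and all the other factors by $a^{-1}$. The latter automorphism lies in $\Phi$. Hence $\Sigma\cap\FR(G)\leq\Phi$, which completes the proof.
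\end{proof}

In the next two subsections, ``$n$ large'' means that $n$ exceeds an absolute constant, and we work in an arbitrary representation of $\Phi$.

\subsection{Adding transvections}
For $a\in A$, the elements $u_i=R_i(a)$ satisfy the hypothesis of Lemma~\ref{l:corr}(1). Indeed,
\begin{equation}\label{e:poison}
u_1u_2=R_{21}^{-1}u_1R_{21},\qquad u_1u_2u_3=(R_{21}R_{31})^{-1}u_1(R_{21}R_{31}).
\end{equation}
The first of these is the relation behind the poison subgroups of Formanek and Procesi \cite{FP}.

\begin{proposition}\label{p:trans}
Let $n$ be large, let $B'\leq A$ and $a\in A$, and put $B=\<B',a\>$. Every $H$-fixed vector $v$ satisfies
\[\delta_{Q(B)}(v)\leq10\big(\delta_{R_1(B')}(v)+\|v-R_1(a)v\|\big).\]
\end{proposition}

\begin{proof}
Put $E_i=1-P_{R_i(B')}$ and $M_i=E_i+M_{R_i(a)}$. Let $\xi=M_1v$ and
\[\mu=\<M_1v,v\>=\delta_{R_1(B')}(v)^2+\|v-R_1(a)v\|^2.\]
Then $\|\xi\|^2\leq5\mu$, the group $H_{\{2,\dots,n\}}$ fixes $\xi$, and $(1\,2)\xi=M_2v$. Each summand of $M_1$ commutes with each summand of $M_2$, and all are positive. Discarding the mixed terms gives
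\[\<M_1v,M_2v\>\geq\|E_1E_2v\|^2+\|(1-R_1(a))(1-R_2(a))v\|^2.\]
By Lemma~\ref{l:corr}(1), the second term is at least $\|v-R_1(a)v\|^2/4$. For $s\in B'$, the same lemma gives
\[\tfrac12\|v-R_1(s)v\|\leq\|(1-R_1(s))(1-R_2(s))E_1E_2v\|\leq4\|E_1E_2v\|.\]
Taking the supremum over $s$ and using \eqref{e:orbit}, we get $\|E_1E_2v\|\geq\delta_{R_1(B')}(v)/8$.

Thus $\<M_1v,M_2v\>\geq\mu/64$. By Corollary~\ref{c:avg}(2), we have $\|P_H\xi\|^2\geq\mu/100$ for large $n$. Now apply Lemma~\ref{l:gap} to $H\leq Q(B)$ and $M_1$.
\end{proof}

The group $B'$ is arbitrary in Proposition~\ref{p:trans}. This is what makes the required rank independent of the number of generators of $A$.

\begin{corollary}\label{c:trans}
For large $n$, the group $Q(A)$ has property (T), and every $H$-fixed $v$ satisfies $\delta_{Q(A)}(v)\leq10\,\delta_{R_1(A)}(v)$.
\end{corollary}

\begin{proof}
For the inequality, take $B'=A$ and $a=1$. For the first assertion, let $a_1,\dots,a_r$ generate $A$. Since $\delta_{R_1(B)}\leq\delta_{Q(B)}$, we can apply the proposition to one generator at a time. This bounds $\delta_{Q(A)}(v)$ by a constant multiple of $\max_i\|v-R_1(a_i)v\|$ for $H$-fixed $v$. The group $H$ has property (T), so we conclude by \eqref{e:tower}.
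\end{proof}

\subsection{Adding partial conjugations}
Let $D=\prod_jC_j(F_n)$, a group normalized by $H$. We write $\mathbb E_J$ for the average over all $2^k$ subsets $J$ of $\{1,\dots,k\}$.

\begin{lemma}\label{l:leaves}
For large $n$, every $H$-fixed $v$ satisfies
\[\delta_D(v)^2\leq2\,\mathbb E_J\|v-C_J(x_1)v\|^2.\]
\end{lemma}

\begin{proof}
Fix $J$, and put $u_i=C_J(x_i)$ and $d=\|v-u_1v\|$. The elements $x_1^{\pm1}x_2^{\pm1}$ are primitive, so Lemma~\ref{l:corr}(2) applies. The vector $\xi=M_{u_1}v$ is fixed by $H_{\{2,\dots,n\}}$ and has norm at most $2d$. Corollary~\ref{c:avg}(2) gives $\|P_H\xi\|^2\geq d^2$ for large $n$. Applying Lemma~\ref{l:gap} to $H\leq\<H,u_1\>$, we get
\[\delta_{C_J(F_n)}(v)\leq\|v-C_J(x_1)v\|.\]

Put $\Pi_J=P_{C_J(F_n)}$. It remains to prove that $1-P_D\leq2\,\mathbb E_J(1-\Pi_J)$. The projections $\Pi_{\{j\}}$ commute with $D$ and with one another, so we may work in one of their joint eigenspaces. If they all equal $1$ there, both sides vanish.

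Otherwise, choose $j$ with $\Pi_{\{j\}}=0$ on this space, and let $j\notin J$. The projection $\Pi_J$ commutes with $C_{J\cup\{j\}}(F_n)$. So the image of $\Pi_J\Pi_{J\cup\{j\}}$ is fixed by both $C_J(F_n)$ and $C_{J\cup\{j\}}(F_n)$. It is then fixed by $C_j(F_n)$, and is zero. Hence $\Pi_J+\Pi_{J\cup\{j\}}\leq1$. Averaging gives $\mathbb E_J\Pi_J\leq\frac12$.
\end{proof}

\begin{proposition}\label{p:Phi}
For large $n$, the group $\Phi$ has property (T).
\end{proposition}

\begin{proof}
Put $Q=Q(A)$ and $M=\mathbb E_JM_{C_J(x_1)}$. Let $v$ be $Q$-fixed, and put $\xi=Mv$ and $\mu=\<Mv,v\>$, so that $\|\xi\|^2\leq4\mu$. We will show that $\|P_Q\xi\|^2\geq\mu/4$. Lemma~\ref{l:gap} then gives
\[\delta_\Phi(v)\leq2\max_J\|v-C_J(x_1)v\|,\]
and the result follows from Corollary~\ref{c:trans} and \eqref{e:tower}.

The vector $v'=v-P_Dv$ is $H$-fixed, and $MP_D=0$. So Lemma~\ref{l:leaves} gives
\[\mu=\<\xi,v'\>=\<P_H\xi,v'\>\leq\|P_H\xi\|\sqrt{2\mu}.\]
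Thus $\|P_H\xi\|^2\geq\mu/2$.

The group $H_{\{2,\dots,n\}}$ fixes $\xi$. We claim that $R_l(A)$ does too, for $l\neq1$. Let $a\in A_j$. If $j\notin J$, then $R_l(a)$ commutes with $C_J(x_1)$. If $j\in J$, then $R_l(a)$ commutes with $C_J(x_1)\iota$. Indeed, this product is conjugation by $x_1$ on the free factor generated by $F_n$ and the $A_i$ with $i\in J$, and is the identity on the remaining factors. Since $\iota$ fixes $v$ and commutes with $C_J(x_1)$, in both cases $R_l(a)$ fixes $C_J(x_1)^{\pm1}v$. This proves the claim.

Consequently $R_1(A)$ fixes all but two of the $2n$ vectors $\xi_i^\pm$ whose average is $P_{W_n}\xi$. So $\delta_{R_1(A)}(P_{W_n}\xi)\leq2\|\xi\|/n$. Corollaries~\ref{c:avg}(1) and \ref{c:trans} now give
\[\delta_Q(P_H\xi)\leq10\,\delta_{R_1(A)}(P_H\xi)=O(n^{-1/2})\|\xi\|.\]
Hence $\|P_Q\xi\|^2=\|P_H\xi\|^2-\delta_Q(P_H\xi)^2\geq\mu/4$ for large $n$.
\end{proof}

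\begin{proof}[Proof of Theorem~\ref{t:main}]
The first statement follows from Lemma~\ref{l:FR} and Proposition~\ref{p:Phi}. Automorphisms of $G$ permute the conjugacy classes of the $A_j$, and each $A_j$ is its own normalizer. So a finite-index subgroup of $\aut(G)$ maps onto $\prod_j\out(A_j)$, with kernel $\FR(G)$. This map factors through the image of that subgroup in $\out(G)$. Thus (1) implies (2), and (2) implies (3), by passing to quotients and finite-index subgroups. Finally (3) implies (1), because property (T) is closed under extensions.
\end{proof}

\section{Property (T) for $\out(A_\G)$}\label{s:raags}

We work in $\out^0(A_\G)$, using the same notation for an automorphism and its outer class.

\subsection{Ordering the generators}
In this subsection and the next, $\G$ has at most $m$ classes, each has at least $n\geq\max(n_0,3)$ vertices, and every SIL is absorbed.

For a class $X$, an automorphism of the free group on $X$ induces an automorphism of $A_X=\<X\>$, which extends by the identity to $A_\G$. Let $H_X$ be the resulting subgroup of $\out^0(A_\G)$, and $W_X$ the image of the signed permutations. Define $H_{X'}$ in the same way for $X'\subset X$. The groups $H_X$ commute with one another. Let $H$ be their product, and let $W$ be the product of the $W_X$. By Theorem~\ref{t:gap}, the group $H$ has property (T).

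We sort the remaining generators into \emph{types}:
\begin{itemize}
\item For classes $X<Y$, the transvections $R_x(y)$ with $x\in X$ and $y\in Y$ form a type. The \emph{indices} of $R_x(y)$ are $x$ and $y$.
\item For a class $Y$ and a big component $K$ associated to it, the elements $\pi^y_K$ with $y\in Y$ form a type. The only index of $\pi^y_K$ is $y$.
\end{itemize}
There are at most $2m^2$ types, and generators of the same type are $W$-conjugate. List the transvection types first. Then list the others, in such a way that multipliers in $Z$ come before multipliers in $Y$ whenever $Z<Y$. Choose a generator $g_t$ of the $t$th type, and put
\[Q_t=\<H,g_1,\dots,g_t\>.\]
The last of these groups is $\out^0(A_\G)$.

\begin{lemma}\label{l:inv}
Let $g=g_{t+1}$ have index set $I$, and let $v$ be $Q_t$-fixed. Then $M_gv$ is fixed by $H_{X-I}$ for every class $X$. It is also fixed by every generator $h$ of one of the first $t$ types whose indices lie outside $I$.
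\end{lemma}

\begin{proof}
The groups $H_{X-I}$ commute with $g$. For the second statement it suffices to show that $g^{-1}hg$ and $ghg^{-1}$ lie in $Q_t$. If $g$ is a transvection, then so is $h$, and they commute. So let $g=\pi^y_K$. In this case $Q_t$ contains all transvections.

Suppose first that $h=R_u(u')$. If $K$ contains both or neither of $u,u'$, then $g$ and $h$ commute. If $u\in K$ and $u'\notin K$, then $u'$ is adjacent to a neighbor of $u$ in $K$. So $u'\in\lk(y)$, and again $g$ and $h$ commute.

Now let $u'\in K$ and $u\notin K$. Then $u\notin\st(y)$, since $u\neq y$ and $y\notin\st(u')$. A neighbor of $u$ outside $\st(y)$ would lie in $\st(u')$ and would connect $u$ to $K$. So there is no such neighbor, and $u\leq y$. The automorphisms $g^{\mp1}hg^{\pm1}$ send $u$ to $uy^{\pm1}u'y^{\mp1}$ and fix the other vertices. They are therefore products of transvections and their inverses.

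Suppose next that $h=\pi^w_{K'}$. If $w\in[y]$, then $K'$ and $K$ are disjoint and contain neither multiplier, so $g$ and $h$ commute. They also commute if $w$ is adjacent to $y$. In the remaining case $y\not\leq w$, by our choice of order. We claim that
\[\pi^y_E\in Q_t\quad\text{for every SIL }(y,w\,|\,E).\]

This is clear if $E$ is a single vertex. Otherwise, let $z$ absorb the SIL. Then $z\leq y$ and $z\leq w$, so $z<y$. Every vertex of $E$ has a neighbor outside $\lk(y)$, so $z\notin E$. Since $\partial E\subset\lk(z)$, the set $E$ is a big component of $\G-\st(z)$. Thus $\pi^z_E\in Q_t$, and the claim follows from
\[R_z(y)\,\pi^z_E\,R_z(y)^{-1}=\pi^z_E\,\pi^y_E.\]

The partial conjugations with multiplier $y$ commute, and their product is trivial in $\out(A_\G)$. We can use this relation to eliminate the component containing $w$. By the claim and Lemma~\ref{l:DW}, we may then write $g=g'q=qg'$, where $q\in Q_t$ and $g'$ commutes with $h$. Hence $g^{\mp1}hg^{\pm1}=q^{\mp1}hq^{\pm1}\in Q_t$.
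\end{proof}

\begin{lemma}\label{l:corr2}
Let $g,g'$ be generators of the same type with disjoint indices. If $v$ is $H$-fixed, then $\<M_gv,M_{g'}v\>\geq\|v-gv\|^2/16$.
\end{lemma}

\begin{proof}
For $g=\pi^y_K$ and $g'=\pi^{y'}_K$, apply Lemma~\ref{l:corr}(2), using that the elements $y^{\pm1}y'^{\pm1}$ are primitive.

Now let $g=R_x(y)$ and $g'=R_{x'}(y')$, with $y,y'\in Y$. For $a\in A_Y$, let $R_x(a)$ send $x$ to $xa$, and put
\[f(a)=\|(1-R_x(y))(1-R_{x'}(a))v\|.\]
The relations \eqref{e:poison} hold here too, so Lemma~\ref{l:corr}(1) gives $f(y)\geq\|v-gv\|/2$. The function $f$ satisfies $f(aa')\leq f(a)+f(a')$, and is invariant under the automorphisms of $A_Y$ that fix $y$. Hence
\[f(y)\leq f(yy')+f(y'^{-1})=2f(y').\]
By \eqref{e:comm}, the inner product in the statement is $f(y')^2$.
\end{proof}

\subsection{When every SIL is absorbed}

\begin{proposition}\label{p:raagT}
If $n$ is sufficiently large in terms of $m$, then $\out^0(A_\G)$ has property (T).
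\end{proposition}

\begin{proof}
Put $c_0=0$ and $c_{t+1}=11c_t+5$. We show by induction that
\begin{equation}\label{e:ind}
\delta_{Q_t}(v)\leq c_t\max_{s\leq t}\|v-g_sv\|\qquad\text{for all $H$-fixed $v$.}
\end{equation}
Since $H$ has property (T), the last case of \eqref{e:ind} proves the proposition. The case $t=0$ is trivial.

Let $g=g_{t+1}$ have index set $I$, and let $v$ be $Q_t$-fixed. Put $d=\|v-gv\|$ and $\xi=M_gv$, so that $\|\xi\|\leq2d$. Let $\bar\xi=P_W\xi$ be the average of the vectors $\sigma\xi$ with $\sigma\in W$. Ignoring signs, $\sigma I$ meets the index set of any given generator for a proportion at most $2/n$ of the elements $\sigma$. By Lemma~\ref{l:inv}, inversions of vertices outside $I$ fix $\xi$.

If $\sigma I$ is disjoint from $I$, it follows that $\<\xi,\sigma\xi\>$ is an inner product of the kind in Lemma~\ref{l:corr2}. If $s\leq t$ and $\sigma I$ avoids the indices of $g_s$, then Lemma~\ref{l:inv} shows that $g_s$ fixes $\sigma\xi$. Therefore
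\[\|\bar\xi\|^2\geq\big(\tfrac1{16}-O(n^{-1})\big)d^2,\qquad\|\bar\xi-g_s\bar\xi\|=O(n^{-1})d\quad(s\leq t).\]

If a class $X$ misses $I$, then $H_X$ fixes $\xi$. To each of the other classes, of which there are at most two, we can apply Corollary~\ref{c:avg}(1). Projections belonging to different classes commute, so
\[\|\bar\xi-P_H\xi\|=O(n^{-1/2})d.\]
Applying \eqref{e:ind} to $P_H\xi$ gives $\delta_{Q_t}(P_H\xi)=c_t\,O(n^{-1/2})d$. As $t\leq2m^2$, we conclude that
\[\|P_{Q_t}\xi\|^2=\|P_H\xi\|^2-\delta_{Q_t}(P_H\xi)^2\geq d^2/25\]
when $n$ is large in terms of $m$. By Lemma~\ref{l:gap}, every $Q_t$-fixed $v$ satisfies $\delta_{Q_{t+1}}(v)\leq5\|v-gv\|$. Together with \eqref{e:tower}, this gives \eqref{e:ind} for $t+1$.
\end{proof}

\subsection{When some SIL is not absorbed}
The next proposition and Proposition~\ref{p:raagT} together prove Theorem~\ref{t:raag}. We use the fact that the outer automorphism group of a free product of three nontrivial finite groups has virtual cohomological dimension one, and so is virtually free \cite{Co,MM}.

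\begin{proposition}
If every class of $\G$ has at least two vertices and some SIL is not absorbed, then $\out(A_\G)$ is large.
\end{proposition}

\begin{proof}
Choose a SIL $(x,w\,|\,E)$ that is not absorbed. We may assume that replacing $x$ or $w$ by a strictly smaller vertex never gives another such SIL. Choose $e\in E$ with no vertex of $E$ strictly below it.

The component $E$ is big, since otherwise $e$ would absorb the SIL. In particular $e\not\leq x$ and $e\not\leq w$. If $x\leq w$ or $x\leq e$, then $\lk(x)\subset\lk(w)$ and $x$ absorbs the SIL. The same holds with $x$ and $w$ exchanged. So $x,w,e$ are pairwise incomparable and nonadjacent. Put
\[\Theta=[x]\cup[w]\cup[e],\qquad\text{so that}\quad A_\Theta=A_{[x]}*A_{[w]}*A_{[e]}.\]

Let $y$ lie strictly below one of $x,w,e$. We claim that $y\notin E\cup\partial E$ and $\partial E\not\subset\lk(y)$. There are two cases, up to symmetry.
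\begin{itemize}
\item Suppose that $y<x$. Then $y\notin E$, as $E$ is big. Also $y\notin\st(w)$, so $y\notin\partial E$. If $\partial E\subset\lk(y)$, then $(y,w\,|\,E)$ is a SIL. It is not absorbed, because $\lk(y)\cap\lk(w)\subset\lk(x)\cap\lk(w)$. This contradicts our choice.
\item Suppose that $y<e$. Then $y\notin E$ by the choice of $e$. Also $y\notin\partial E$, since $x\notin\st(e)$. It follows that $\lk(y)\subset\partial E$. Equality would mean that $y$ absorbs the SIL.
\end{itemize}
By the claim, $E$ misses $\st(y)$, and some vertex of $\partial E$ lies outside $\st(y)$. That vertex is adjacent to $E$ and to all of $[x]\cup[w]$. So $\Theta-\st(y)$ lies in one component of $\G-\st(y)$. Every partial conjugation with multiplier $y$ therefore restricts on $A_\Theta$ to the identity or to conjugation by $y$.

Let $U$ be the set of vertices $u$ for which none of $u\leq x$, $u\leq w$, $u\leq e$ holds. It is closed upwards, so the generators of $\out^0(A_\G)$ preserve its normal closure and act on the quotient $A_{\G-U}$. In this quotient they preserve $A_\Theta$ up to conjugacy, and they preserve the conjugacy classes of its three free factors. We check this for each kind of generator.
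\begin{itemize}
\item Inversions preserve each factor. So do transvections, since one that moves a vertex of $\Theta$ has its multiplier in the same class or in $U$.
\item A partial conjugation with multiplier in $U$ acts trivially. Multipliers outside $U\cup\Theta$ were treated above.
\item A partial conjugation with multiplier in $\Theta$ preserves the factor containing its multiplier. Each of the other two classes lies in a big component, so is fixed or conjugated as a whole.
\end{itemize}
As $A_\Theta$ is a retract of $A_{\G-U}$, its normalizer acts on it by inner automorphisms. So restriction gives a well-defined homomorphism to $\out(A_\Theta)$.

Let $V_1,V_2,V_3$ be the mod $2$ abelianizations of $A_{[x]},A_{[w]},A_{[e]}$. We obtain a homomorphism
\[\out^0(A_\G)\to\out(V_1*V_2*V_3).\]
The images of the $\pi^y_E$ with $y\in[x]\cup[w]$ generate the group of automorphisms that conjugate $V_3$ by an element of $V_1*V_2$. This group embeds in $\out(V_1*V_2*V_3)$. It is isomorphic to $V_1*V_2$, which contains $F_2$ because $|V_1|,|V_2|\geq4$. The image of $\out^0(A_\G)$ is thus virtually a non-abelian free group, and $\out(A_\G)$ is large.
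\end{proof}

\begin{thebibliography}{99}

\bibitem{An} N.~Andrew. Serre's property (FA) for automorphism groups of free products. \emph{J. Group Theory} 24, 2021.

\bibitem{AMP} J.~Aramayona and C.~Mart\'inez-P\'erez. On the first cohomology of automorphism groups of graph groups. \emph{J. Algebra} 452:17--41, 2016.

\bibitem{BHV} B.~Bekka, P.~de la Harpe, and A.~Valette. \emph{Kazhdan's property (T)}. Cambridge University Press, 2008.

\bibitem{Br} M.~R. Bridson. The rhombic dodecahedron and semisimple actions of $\aut(F_n)$ on CAT(0) spaces. \emph{Fund. Math.} 214:13--25, 2011.

\bibitem{CV} R.~Charney and K.~Vogtmann. Finiteness properties of automorphism groups of right-angled Artin groups. \emph{Bull. Lond. Math. Soc.} 41:94--102, 2009.

\bibitem{Co} D.~J. Collins. The automorphism group of a free product of finite groups. \emph{Arch. Math.} 50:385--390, 1988.

\bibitem{DW} M.~B. Day and R.~D. Wade. Subspace arrangements, BNS invariants, and pure symmetric outer automorphisms of right-angled Artin groups. \emph{Groups Geom. Dyn.} 12:173--206, 2018.

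\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Invent. Math.} 179:303--347, 2010.

\bibitem{FP} E.~Formanek and C.~Procesi. The automorphism group of a free group is not linear. \emph{J. Algebra} 149:494--499, 1992.

\bibitem{Gi} N.~D. Gilbert. Presentations of the automorphism group of a free product. \emph{Proc. London Math. Soc.} 54:115--140, 1987.

\bibitem{GL} F.~Grunewald and A.~Lubotzky. Linear representations of the automorphism group of a free group. \emph{Geom. Funct. Anal.} 18:1564--1608, 2009.

\bibitem{GS} V.~Guirardel and A.~Sale. Vastness properties of automorphism groups of RAAGs. \emph{J. Topol.} 11:30--64, 2018.

\bibitem{JW} C.~A. Jensen and N.~Wahl. Automorphisms of free groups with boundaries. \emph{Algebr. Geom. Topol.} 4:543--569, 2004.

\bibitem{KKN} M.~Kaluba, D.~Kielak, and P.~W. Nowak. On property (T) for $\aut(F_n)$ and $\mathrm{SL}_n(\Z)$. \emph{Ann. of Math.} 193:539--562, 2021.

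\bibitem{KNO} M.~Kaluba, P.~W. Nowak, and N.~Ozawa. $\aut(F_5)$ has property (T). \emph{Math. Ann.} 375:1169--1191, 2019.

\bibitem{La} M.~R. Laurence. A generating set for the automorphism group of a graph group. \emph{J. London Math. Soc.} 52:318--334, 1995.

\bibitem{Mc} J.~McCool. A faithful polynomial representation of $\out F_3$. \emph{Math. Proc. Cambridge Philos. Soc.} 106:207--213, 1989.

\bibitem{MM} D.~McCullough and A.~Miller. Symmetric automorphisms of free products. \emph{Mem. Amer. Math. Soc.} 122, no.~582, 1996.

\bibitem{Ne} Yu.~A. Neretin. Several remarks on groups of automorphisms of free groups. \emph{J. Math. Sci.} 215, 2016.

\bibitem{Ni} M.~Nitsche. Computer proofs for property (T), and SDP duality. arXiv:2009.05134.

\bibitem{Ol} G.~I. Olshanski. Unitary representations of the infinite symmetric group: a semigroup approach. In \emph{Representations of Lie groups and Lie algebras}, Akad\'emiai Kiad\'o, 1985.

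\bibitem{Oz} N.~Ozawa. Noncommutative real algebraic geometry of Kazhdan's property (T). \emph{J. Inst. Math. Jussieu} 15:85--90, 2016.

\bibitem{Oz2} N.~Ozawa. A substitute for Kazhdan's property (T) for universal nonlattices. \emph{Anal. PDE} 17, 2024.

\bibitem{Sale} A.~Sale. On virtual indicability and property (T) for outer automorphism groups of RAAGs. \emph{Groups Geom. Dyn.} 18, 2024.

\bibitem{Se} H.~Servatius. Automorphisms of graph groups. \emph{J. Algebra} 126:34--60, 1989.

\bibitem{Sh} Y.~Shalom. Rigidity of commensurators and irreducible lattices. \emph{Invent. Math.} 141:1--54, 2000.

\bibitem{W} M.~Wiedmer. Right-angled Artin groups as finite-index subgroups of their outer automorphism groups. arXiv:2209.02033.

\end{thebibliography}

\end{document}
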